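\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\fg{\mathfrak g}\def\fa{\mathfrak a}\def\fm{\mathfrak m}\def\fc{\mathfrak c}
\def\dt{\widehat{\mathfrak t}}\def\dG{\widehat G}\def\dT{\widehat T}
\def\fZ{\mathfrak Z}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\cY{\mathcal Y}\def\cC{\mathcal C}\def\cK{\mathcal K}
\def\Omod{\cO_{\rm mod}}\def\End{{\rm End}}\def\Ad{{\rm Ad}}
\def\Wh{{\rm Wh}}\def\Ind{{\rm Ind}}\def\Re{{\rm Re}\,}

\title{The Bernstein center of a real reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
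\tableofcontents

\section*{Introduction}
In this paper we determine the Bernstein center of a quasi-split real reductive group. We identify it with an algebra of holomorphic functions on a space built from the $L$-group, and also with the algebra of all endomorphisms of the Gelfand--Graev representation. For a group which is not quasi-split, we show that the same functions still act as central multipliers.

Let $G$ be the group of real points of a connected reductive group. The Paley--Wiener theorems of J.~Arthur \cite{A} and P.~Delorme \cite{D} characterize the Fourier transforms of test functions on $G$ by growth conditions and by an infinite, implicitly given family of linear relations. E.~P.~van den Ban and S.~Souaifi \cite{BS} proved that the two families of relations are equivalent, and that both say that every finite jet of the transform comes from the Hecke algebra.

A principal use of such theorems is to produce multipliers, that is, scalar functions on the dual of $G$ which preserve the space of Fourier transforms. For a $p$-adic group J.~Bernstein \cite{B1} found all of them. For a real group, Arthur obtained multipliers of $K$-finite test functions from functions of the infinitesimal character. We ask for the complete list.

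The setting for this question is Casselman's algebra $\cS(G)$ of rapidly decreasing functions. The \emph{Bernstein center} $\fZ(G)$ is the algebra of continuous endomorphisms of $\cS(G)$ which commute with left and right translations; see \cite{Lu} for a recent discussion of this definition. An element $z\in\fZ(G)$ acts on an irreducible representation $\pi$ by a scalar $\hat z(\pi)$. The strongest earlier result known to us is due to R.~Beuzart-Plessis, Y.~Liu, W.~Zhang and X.~Zhu \cite[\S2]{BLZZ}. They show that entire functions of the infinitesimal character, subject to suitable growth conditions, come from $\fZ(G)$. These do not exhaust the center, already for ${\rm PGL}_2(\R)$.

We now describe the missing variable. Let ${}^LG=\dG\rtimes\{1,\theta\}$. Following J.~Adams, D.~Barbasch and D.~Vogan \cite{ABV}, we write a Langlands parameter $\phi$ as a pair $(y,\Lambda)$, where $\Lambda\in\widehat\fg$ represents the infinitesimal character and $y\in\dG\theta$ is a square root of $\exp(2\pi i\Lambda)$. If $G$ is of adjoint type, we form the fiber product
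$$
\Omega=(\dG\theta/\!/\dG)\times_{\dG/\!/\dG}(\widehat\fg/\!/\dG)
$$
with respect to the maps $y\mapsto y^2$ and $\Lambda\mapsto\exp(2\pi i\Lambda)$. For general $G$ the exponential must be taken in the universal cover of $\dG$, see Definition \ref{d:Omega}. Each parameter $\phi$ gives a point $\omega(\phi)$ of the complex space $\Omega$, and hence so does each irreducible representation. Let $\Omod(\Omega)$ be the algebra of holomorphic functions on $\Omega$ which grow at most polynomially in $\Lambda$ as long as $\phi$ stays at bounded distance from the tempered parameters.

Our main result, Theorem \ref{t:main}, has two parts.
\begin{enumerate}
\item[(a)] For every $G$ and every $m\in\Omod(\Omega)$ there is a unique $z\in\fZ(G)$ with $\hat z=m\circ\omega$.
\item[(b)] If $G$ is quasi-split and $\cW$ is its Gelfand--Graev representation on rapidly decreasing Whittaker functions, then
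$$
\Omod(\Omega)\;\simeq\;\fZ(G)\;\simeq\;\End_G(\cW).
$$
\end{enumerate}
No $K$-finiteness is assumed. We do not determine whether (a) gives all of $\fZ(G)$ when $G$ is not quasi-split.

For example, let $G={\rm PGL}_2(\R)$. Then $\Omega$ consists of the two lines of principal series, crossing at the discrete series. The center consists of the pairs $(m_+,m_-)$ of even entire functions which agree on $\frac12+\Z$ and have polynomial growth on this set and on every vertical strip. The pair $m_\pm(s)=\pm e^{-s^4}\cos\pi s$ is not a function of the infinitesimal character.

Part (b) is the archimedean counterpart of the local Langlands correspondence in families. For $p$-adic groups see \cite{BH} for the second isomorphism, on generic components, and \cite{HM}, \cite{FS} for the first. As consequences we obtain the archimedean forms of the conjectures on the stable center in \cite{H}. For quasi-split $G$ every element of $\fZ(G)$ is stable, and it transfers along every homomorphism of $L$-groups into ${}^LG$, compatibly with endoscopy. We also solve the scalar case of the Arthur--Campoli relations: the holomorphic functions which preserve them are exactly the holomorphic functions on $\Omega$.

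The shape of the answer has algebraic precursors. For a single block, fiber products of rings of invariants occur in the work of W.~Soergel \cite{So} and of R.~Bezrukavnikov and K.~Vilonen \cite{BV}. P.~Scholze \cite{Sc} has put the parameters of \cite{ABV} into analytic families and related them to locally analytic representations. Those results are not used here. We do borrow two techniques. Weighted $L^2$-norms are estimated by tensoring with finite dimensional representations, as in \cite{BLZZ}. The same operation reduces general functions to spherical ones, as in the proofs of the Casselman--Wallach theorem in \cite{W} and \cite{BK}.

In Section \ref{s:Omega} we construct $\Omega$, reduce the recognition of its holomorphic functions to rank one, and prove a division lemma. In Section \ref{s:mult} we derive a commutation rule between multipliers and polynomial functions on $G$, which gives (a). In Section \ref{s:GG} we attach a function of moderate growth on $\Omega$ to each endomorphism of $\cW$. Here the relations involving derivatives are obtained from the double commutant theorem of \cite{BS}. Section \ref{s:main} contains the main theorem and its consequences.

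\section{Notation and preliminaries}
Let $\mathbf G$ be a connected reductive group over $\R$, let $G=\mathbf G(\R)$, and let $K$ be a maximal compact subgroup. Complex groups are included by restriction of scalars. We write $U(\fg)$ for the complex enveloping algebra and $Z(\fg)$ for its center.

By a representation we mean a smooth admissible Fr\'echet representation of moderate growth and finite length. These form a category equivalent to that of Harish-Chandra modules \cite[Ch.~11]{W}. Induction is normalized. A \emph{principal series} is induced from an irreducible representation of a minimal Levi subgroup. Every irreducible representation embeds into a principal series.

The Fr\'echet space $\cS(G)$ consists of the smooth functions $f$ for which the seminorms
\begin{equation}\label{e:semi}
\|p\cdot L_uR_{u'}f\|_{L^2(G)},\qquad p\in\C[\mathbf G],\quad u,u'\in U(\fg),
\end{equation}
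are finite. If $z\in\fZ(G)$, then $(zf_1)*f_2=f_1*(zf_2)$. Hence $\pi(f)v\mapsto\pi(zf)v$ defines an endomorphism of the Harish-Chandra module of any representation $\pi$. For irreducible $\pi$ this is a scalar $\hat z(\pi)$. By the Plancherel formula, $\hat z$ determines $z$.

The principal series come in holomorphic families. The $n$-jets of such a family at a point form a representation, namely $\pi^{(E)}$ of \cite[\S2]{BS} for $E=\cO_0/\mathcal M^{n+1}$. We call a finite direct sum of these a \emph{jet module}. Taking jets commutes with induction, and a holomorphic function of the inducing parameter acts on every jet module by an intertwining operator.

Let $\mathbb H(G,K)$ be the algebra of bi-$K$-finite distributions supported in $K$.

\begin{lemma}[{\cite[Cor.~5.4]{BS}}]\label{l:BS}
Let $V$ be a Harish-Chandra module and $A$ a $K\times K$-finite linear endomorphism of $V$. Then $A$ is the action of an element of $\mathbb H(G,K)$ if and only if, for every $l$, its diagonal action on $V^l$ preserves all submodules.
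\end{lemma}

Finally we recall the usual parametrix. On any Lie group, let $\Delta$ be the sum of the squares of a basis of the Lie algebra. For every $k$ there are $l$ and compactly supported $C^k$-functions $\varphi_1,\varphi_2$ with
\begin{equation}\label{e:par}
\delta_e=\varphi_1*\Delta^l+\varphi_2 .
\end{equation}

\section{The space of parameters}\label{s:Omega}
\subsection{Langlands parameters}
Let $\theta$ preserve a pinning of $\dG$ with maximal torus $\dT$, and let $X_*\subset\dt$ be the cocharacter lattice of $\dT$. The weights and roots of $\mathbf G$ lie in $X_*$, and its coroots $\alpha^\vee$ are linear forms on $\dt$. Let $Q\subset X_*$ be the root lattice and $W$ the Weyl group. We put $\fc=\dt/W$, so that $Z(\fg)=\C[\fc]$, and use the same symbol for a point of $\dt$ and its image in $\fc$. Real parts refer to $X_*\otimes\R$. We fix a norm on $\dt$ invariant under $W$ and $\theta$.

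Let $\phi$ be a Langlands parameter, defined on $W_\R=\C^\times\cup j\C^\times$. Write $\phi(z)=z^\Lambda\bar z^{\Lambda'}$ for $z\in\C^\times$ and put $y=\exp(\pi i\Lambda)\phi(j)$. By \cite[Prop.~5.6]{ABV} this identifies parameters with pairs $(y,\Lambda)\in\dG\theta\times\widehat\fg$ such that $\Lambda$ is semisimple,
$$
y^2=\exp(2\pi i\Lambda)\quad\hbox{and}\quad[\Lambda,\Ad(y)\Lambda]=0.
$$
We impose no relevance condition. Every parameter is conjugate to one in \emph{normal form}, which means that $\Lambda\in\dt$ and that $y$ normalizes $\dT$. Then $y$ acts on $\dt$ by an involution $\vartheta\in W\theta$, and $\Lambda-\vartheta\Lambda\in X_*$. We put
$$
\Re\phi=\tfrac12\Re(\Lambda+\vartheta\Lambda).
$$
The representations attached to $\phi$ in \cite{L} have infinitesimal character $\Lambda$, and $\Re\phi$ is conjugate to their Langlands exponent. For $\kappa\in X_*$ and $\lambda\in\dt^{\,\vartheta}$, the pairs
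\begin{equation}\label{e:ops}
(y,\Lambda+\kappa)\quad\hbox{and}\quad(\exp(\pi i\lambda)y,\Lambda+\lambda)
\end{equation}
are again parameters in normal form. For a torus, the first operation is multiplication by the algebraic character $\kappa$. This is checked directly for $\R^\times$, $S^1$ and $\C^\times$, of which every real torus is a product.

Let $\Phi$ be the set of $\dT$-conjugacy classes of parameters in $\dT\theta\times\dt$. It is the group of quasi-characters $\chi$ of the minimal Levi subgroup $T$ of the quasi-split inner form, with $\Lambda=d\chi$. Its components are cosets of $\dt^{\,\theta}$, and $d:\Phi\to\dt$ is proper with finite kernel.

A coroot is called \emph{integral} for $\chi$ if $\alpha^\vee(d\chi)\in\Z$. No coroot vanishes on $\dt^{\,\theta}$, since this space contains the sum of the positive roots. Hence the characters without integral coroots are dense in $\Phi$.

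\subsection{The space $\Omega$}
Let $\widetilde G$ be the universal cover of $\dG$, and let $e(\Lambda)=\exp(2\pi i\Lambda)$, computed in $\widetilde G$. The map $e$ identifies $\dt/Q$ with the preimage of $\dT$, and $X_*/Q$ with the kernel of the covering.

Let $\cY$ be the set of $\dG$-conjugacy classes of pairs $(y,x)$, where $y\in\dG\theta$ is semisimple and $x\in\widetilde G$ lies over $y^2$. The group $X_*/Q$ acts on $\cY$ by multiplication on $x$. Note that a connected subgroup of $\dG$ which centralizes $y^2$ also fixes $x$.

\begin{lemma}\label{l:Y}
The map $(y,\Lambda)\mapsto(y,e(\Lambda))$ induces a bijection $\Phi/(W^\theta\ltimes Q)\to\cY$. Give $\cY$ the resulting complex structure. If $\mathfrak s$ is the Lie algebra of a torus centralizing $y$, then $\lambda\mapsto(\exp(\pi i\lambda)y,e(\lambda)x)$ is a holomorphic map $\mathfrak s\to\cY$.
\end{lemma}

\begin{proof}
Every semisimple element of $\dG\theta$ is conjugate to some $y\in\dT\theta$. For such $y$, the identity component $\dT_0$ of $\dT^\theta$ is a maximal torus of the centralizer of $y$, and the centralizer of $\dT_0$ in $\dG$ is $\dT$; see \cite[\S6]{Bo}. This gives surjectivity.

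Suppose that $g$ conjugates one pair with $y\in\dT\theta$ to another. After changing $g$ by an element of the connected centralizer of $y$, it normalizes $\dT_0$, hence $\dT$. Its class in $W$ then commutes with $\theta$. Since the elements of $W^\theta$ have $\theta$-fixed representatives, the first assertion follows. The action of $W^\theta\ltimes Q$ is proper, so the quotient is a complex space.

For the last assertion, conjugate $y$ into $\dT\theta$ and $\mathfrak s$ into $\dt^{\,\theta}$. The map then lifts to an affine map into $\Phi$.
\end{proof}

Put $\cC=\dt/(W\ltimes Q)$. The stabilizer of $\Lambda$ in $W\ltimes Q$ is generated by the reflections in the hyperplanes $\alpha^\vee=l$, $l\in\Z$, which pass through $\Lambda$. Therefore $\cC$ is a complex manifold. There are natural maps $\cY\to\cC$ and $\fc\to\cC$.

\begin{definition}\label{d:Omega}
Let $\Omega\subset\cY\times\fc$ be the fiber product over $\cC$, with its reduced structure. For a parameter $\phi=(y,\Lambda)$ put $\omega(\phi)=((y,e(\Lambda)),\Lambda)\in\Omega$. For an irreducible representation $\pi$ with parameter $\phi$ put $\omega(\pi)=\omega(\phi)$.
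\end{definition}

The fiber of $\fc\to\cC$ through $d\chi$ consists of the points $d\chi+\kappa$ with $\kappa\in Q$. Hence $\omega:\Phi\to\Omega$ is surjective, and we regard $\cO(\Omega)$ as a subalgebra of $\cO(\Phi)$.

Locally, $\fc\to\cC$ is a finite map between manifolds of equal dimension, so it is flat. Let $\Lambda_1,\dots,\Lambda_k\in\fc$ be distinct points over the image of $\gamma_0\in\cY$. The sum of the local rings at these points is free over the local ring of $\cC$. By Nakayama's lemma it has a basis consisting of polynomials $b_i\in Z(\fg)$. By base change, every function holomorphic near the points $(\gamma_0,\Lambda_l)$ of $\Omega$ has an expansion
\begin{equation}\label{e:exp}
m(\gamma,\Lambda)=\sum_i a_i(\gamma)\,b_i(\Lambda),
\end{equation}
with $a_i$ holomorphic near $\gamma_0$. The same holds with $\Phi$ in place of $\cY$.

\begin{lemma}\label{l:reps}
\begin{enumerate}
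\item[(a)] Let $\sigma$ be an essentially square integrable representation of a Levi subgroup, with parameter $\phi$ viewed in ${}^LG$. Every constituent $\pi$ of the induced representation satisfies $\omega(\pi)=\omega(\phi)$. In particular, $\omega(\pi)$ is defined for every principal series $\pi$.
\item[(b)] Let $F$ be an irreducible algebraic representation of $\mathbf G$, and $c\in X_*/Q$ the class of its weights. Let $\pi$ be a principal series, with $\omega(\pi)=(\gamma,\Lambda)$. Outside finitely many hyperplanes in each family, $\pi\otimes F$ is a direct sum of principal series $\pi'$ with $\omega(\pi')=(c\gamma,\Lambda+\kappa)$, where $\kappa$ is a weight of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The induced representation in (a) has the same constituents as a sum of standard representations with parameter $\phi=(y,\Lambda)$. By \cite[Prop.~1.11]{ABV}, the orbit of $\phi$ in the geometric parameter space lies in the closure of the orbit of the parameter of $\pi$. By the description of that space in \cite[Ch.~6]{ABV}, the latter parameter is then conjugate to $(y,\Ad(g)\Lambda)$, for some $g$ in the connected centralizer of $y^2$. Such a $g$ fixes $e(\Lambda)$, which proves (a).

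Let $\pi$ be induced from $\xi$. Then $\pi\otimes F$ is filtered with quotients induced from $\xi\otimes F_\mu$, where $F_\mu$ runs over the restricted weight spaces. For different $\mu$, the eigenvalues of the Casimir element differ by non-constant affine functions of the continuous parameter. So the filtration splits outside finitely many hyperplanes.

The minimal Levi subgroup is compact modulo its split center, so $\xi\otimes F_\mu$ is semisimple. The highest weights of its summands, as characters of a Cartan subgroup, are products of that of $\xi$ with weights $\kappa$ of $F$. In the construction of \cite[\S3]{L}, multiplying this character by $\kappa$ multiplies the parameter by the cocycle of $\kappa$. This is the first operation in (\ref{e:ops}), and $e(\Lambda+\kappa)=c\,e(\Lambda)$.
\end{proof}

\subsection{A criterion in codimension one}
For $\chi_0\in\Phi$, let $Q(\chi_0)$ be the finite set of $\kappa\in Q$ with $d\chi_0+\kappa\in Wd\chi_0$. We say that $m\in\cO(\Phi)$ \emph{descends at} $\chi_0$ if there is a function $\tilde m$, holomorphic near $(\chi_0,d\chi_0)\in\Phi\times\fc$, such that
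\begin{equation}\label{e:desc}
m(\chi\kappa)=\tilde m(\chi,d\chi+\kappa)\qquad(\kappa\in Q(\chi_0),\ \chi\hbox{ near }\chi_0).
\end{equation}
Let $\Phi_1$ be the set of characters whose integral coroots have proportional restrictions to $\dt^{\,\theta}$. It is invariant under $W^\theta\ltimes Q$, and its complement is analytic of codimension at least two.

\begin{lemma}\label{l:crit}
If $m\in\cO(\Phi)$ is $W^\theta$-invariant and descends at all points of $\Phi_1$, then $m\in\cO(\Omega)$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be arbitrary and let $b_1,\dots,b_n$ be a basis as in (\ref{e:exp}) for the single point $d\chi_0$. For $\chi$ near $\chi_0$, the points $d\chi+\kappa$, $\kappa\in Q(\chi_0)$, form the part near $d\chi_0$ of a fiber of $\fc\to\cC$. If $\chi$ has no integral coroots, they are $n$ distinct unramified points. Thus the system
$$
\sum_i a_i(\chi)\,b_i(d\chi+\kappa)=m(\chi\kappa)\qquad(\kappa\in Q(\chi_0))
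$$
has a unique meromorphic solution $(a_i)$.

Let $\chi_1\in\Phi_1$ be near $\chi_0$. The $b_i$ remain a basis for the nearby fiber. Expanding the functions $\tilde m$ given at the points $\chi_1\kappa$, we obtain a holomorphic solution near $\chi_1$. By Hartogs' theorem the $a_i$ are holomorphic. So $m$ descends everywhere.

If $\omega(\chi')=\omega(\chi)$, then $\chi'$ is $W^\theta$-conjugate to $\chi\kappa$ with $\kappa\in Q(\chi)$. Hence $m$ defines a function on $\Omega$. Averaging $\tilde m$ over the finite stabilizer of $\chi_0$ in $W^\theta\ltimes Q$ gives a local holomorphic extension of this function to $\cY\times\fc$.
\end{proof}

\subsection{Functions of moderate growth}
\begin{definition}
A function $m\in\cO(\Omega)$ is \emph{moderate} if for every $R$ there is a $C$ such that
$$
|m(\omega(\phi))|\le(2+|\Lambda|)^C
$$
for all parameters $\phi=(y,\Lambda)$ in normal form with $|\Re\phi|\le R$. The algebra of these functions is denoted by $\Omod(\Omega)$.
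\end{definition}

For $k\geq0$ let $D_k=\prod_\alpha\prod_{l=-k}^{k}(\alpha^\vee-l)\in Z(\fg)$, where $\alpha$ runs over all roots. This polynomial may vanish identically on a family of tempered parameters. Nevertheless one can divide by it.

\begin{lemma}\label{l:div}
If $m\in\cO(\Omega)$ and $D_km$ is moderate, then $m$ is moderate.
\end{lemma}

\begin{proof}
Let $\phi=(y,\Lambda)$ be in normal form, with $|\Re\phi|\le R$. Suppose that $\vartheta\alpha=-\alpha$ for a root $\alpha$, and let $\mathfrak s\simeq\mathfrak{sl}_2$ be the corresponding subalgebra of $\widehat\fg$. Then $y$ acts on $\mathfrak s$ by an automorphism which is $-1$ on the Cartan line $\C\alpha$. Such an automorphism is an involution. Hence $y^2$ centralizes $\mathfrak s$, and $\alpha^\vee(\Lambda)\in\Z$.

Choose $g$ in the connected subgroup with Lie algebra $\mathfrak s$ such that $y'=gyg^{-1}$ fixes $\alpha$. On $\ker\alpha^\vee\subset\dt$, the elements $y'$ and $y$ act in the same way. As $g$ fixes $e(\Lambda)$, the pair $\phi'=(y',\Lambda)$ is a parameter in normal form, and
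$$
\omega(\phi')=\omega(\phi),\qquad \dim\dt^{\,\vartheta'}=\dim\dt^{\,\vartheta}+1,\qquad
\Re\phi'=\Re\phi+\tfrac12\alpha^\vee(\Lambda)\alpha .
$$
We perform this step as long as there is such a root with $|\alpha^\vee(\Lambda)|\le k$. It can be done at most $\dim\dt$ times. After increasing $R$ by a fixed amount, we may therefore assume that $|\alpha^\vee(\Lambda)|\ge k+1$ whenever $\vartheta\alpha=-\alpha$.

For each of the finitely many $\vartheta$, fix $\lambda\in\dt^{\,\vartheta}$ on which all the other coroots are non-zero. The polynomial $t\mapsto D_k(\Lambda+t\lambda)$ has bounded degree, and its leading coefficient is bounded away from zero. So it is bounded away from zero on some circle $|t|=r\le1$, uniformly in $\phi$. By Lemma \ref{l:Y}, the function $t\mapsto m(\omega(\exp(\pi it\lambda)y,\Lambda+t\lambda))$ is entire. The maximum principle now gives the estimate at $t=0$.
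\end{proof}

\begin{lemma}\label{l:many}
The moderate functions separate the points of $\Omega$. Given $m\in\cO(\Omega)$, a finite subset of $\Phi$ and an integer $n$, there is a moderate function with the same $n$-jets as $m$ on this subset.
\end{lemma}

\begin{proof}
Let $p_j$ be homogeneous generators of $Z(\fg)$ whose degrees $d_j$ divide $d$. Put $p_j^*(\Lambda)=\overline{p_j(-\theta\bar\Lambda)}$ and $P=\sum_j(p_jp_j^*)^{d/d_j}$. This homogeneous polynomial is positive away from $0$ on each real subspace $\{\Lambda+\vartheta\bar\Lambda=0\}$. For a parameter we have $\Lambda+\vartheta\bar\Lambda=2\Re\phi$. Hence $\Re P(\Lambda)\ge\epsilon|\Lambda|^{2d}-C_R$ when $|\Re\phi|\le R$, for some $\epsilon>0$.

The group $\Phi/Q$ is a product of copies of $\C$ and $\C^\times$ with a finitely generated group. So the span $\mathcal R$ of its holomorphic characters realizes arbitrary jets at finitely many points. Each element of $\mathcal R$ is $O(e^{C|d\chi|})$. It follows that the functions in $e^{-P}\,\mathcal R^{W^\theta}Z(\fg)$ are moderate. They separate points. By averaging over $W^\theta$ and applying (\ref{e:exp}) to $e^Pm$, we see that they have the required jets.
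\end{proof}

\section{Construction of multipliers}\label{s:mult}
\subsection{Tensoring with a finite dimensional representation}
Let $F$ and $c$ be as in Lemma \ref{l:reps}(b). Let $\iota,\iota':U(\fg)\to U(\fg)\otimes\End(F)$ be the homomorphisms with $\iota(X)=X\otimes1$ and $\iota'(X)=X\otimes1+1\otimes X$ for $X\in\fg$. Let $\cK$ be the commutant of $\iota'(\fg)$, studied by B.~Kostant in \cite{K2}. It acts on $\pi\otimes F$ for every $\pi$. Both $\iota$ and $\iota'$ map $Z(\fg)$ into its center.

\begin{lemma}\label{l:K}
The algebra $\cK$ is free of finite rank over $\iota(Z(\fg))$, and also over $\iota'(Z(\fg))$. The map $\iota\otimes\iota'$ on $Z(\fg)\otimes Z(\fg)$ factors through the coordinate ring of the variety
$$
\Gamma=\{(\Lambda,\Lambda+\kappa):\Lambda\in\dt,\ \kappa\hbox{ a weight of }F\}\subset\fc\times\fc.
$$
\end{lemma}

\begin{proof}
By \cite{K1}, $U(\fg)$ is the tensor product of $Z(\fg)$ with an adjoint module of finite multiplicities. This gives freeness for $\iota$. The linear map $u\otimes A\mapsto\iota'(u)(1\otimes A)$ is equivariant for the adjoint action. It is bijective, since it is the identity on leading terms. It turns multiplication by $\iota(z)$ into multiplication by $\iota'(z)$, which gives freeness for $\iota'$.

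An element vanishing on $\Gamma$ annihilates the semisimple module $F'\otimes F$, for every irreducible finite dimensional $\fg$-module $F'$. These modules $F'$ separate the elements of $U(\fg)$, so the last assertion follows.
\end{proof}

\begin{prop}\label{p:comm}
Let $m\in\Omod(\Omega)$. There are finitely many $m_j,m_j'\in\Omod(\Omega)$ and $\beta_j,\beta_j'\in\cK$ with the following property. Let $\omega_1=(\gamma,\Lambda)\in\Omega$, let $\kappa$ be a weight of $F$, and put $\omega_2=(c\gamma,\Lambda+\kappa)$. Let $v$ be a vector in a $\cK$-module on which $\iota(Z(\fg))$ acts by $\Lambda$ and $\iota'(Z(\fg))$ acts by $\Lambda+\kappa$. Then
\begin{align}
\textstyle\sum_j m_j(\omega_1)\beta_jv&=m(\omega_2)v,\label{e:c1}\\
\textstyle\sum_j m_j'(\omega_2)\beta_j'v&=m(\omega_1)v.\label{e:c2}
\end{align}
\end{prop}

\begin{proof}
We shall use only the properties of $\cK$ in Lemma \ref{l:K}. They are unchanged if we exchange $\iota$ and $\iota'$ and replace the weights by their negatives. So it suffices to prove (\ref{e:c1}). Let $\beta_j$ be a basis of $\cK$ over $\iota(Z(\fg))$.

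Suppose that $\Lambda+\kappa$ and $\Lambda+\kappa'$ are $W$-conjugate, for two distinct weights. Then $\Lambda$ is fixed by one of finitely many non-trivial elements of $W\ltimes Q$. The fixed set of each of these lies in a hyperplane $\alpha^\vee=l$. Thus there is a $k$ such that no such coincidence occurs on $\dt_k=\{\Lambda\in\dt:D_k(\Lambda)\ne0\}$.

The map $\dt_k\to\fc$ is \'etale, and the pull-back of $\Gamma$ is the disjoint union of the graphs of the maps $\Lambda\mapsto\Lambda+\kappa$. The idempotents of these components have images $\sum_je_{\kappa j}\beta_j$ in $\C[\dt_k]\otimes_{Z(\fg)}\cK$, with $e_{\kappa j}\in\C[\dt_k]$. In this algebra,
\begin{equation}\label{e:idem}
\iota'(b)=\sum_{\kappa,j}b(\,\cdot+\kappa)\,e_{\kappa j}\,\beta_j\qquad(b\in Z(\fg)).
\end{equation}

Now fix $(\gamma_0,\Lambda_0)\in\Omega$. Expand $m=\sum a_ib_i$ as in (\ref{e:exp}) near all the points $(c\gamma_0,\Lambda_0+\kappa)$. Write $\iota'(b_i)=\sum_j\iota(b_{ij})\beta_j$, and define near $(\gamma_0,\Lambda_0)$
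$$
m_j(\gamma,\Lambda)=\sum_ia_i(c\gamma)\,b_{ij}(\Lambda).
$$
These functions are holomorphic and satisfy (\ref{e:c1}). By (\ref{e:idem}),
\begin{equation}\label{e:mj}
m_j(\gamma,\Lambda)=\sum_\kappa e_{\kappa j}(\Lambda)\,m(c\gamma,\Lambda+\kappa)\qquad(\Lambda\in\dt_k).
\end{equation}
The points with $D_k(\Lambda)\neq0$ are dense in $\Omega$. So the local definitions agree on overlaps, and $m_j\in\cO(\Omega)$.

Choose $n$ such that all $D_k^ne_{\kappa j}$ are polynomials. After multiplication by $D_k^n$, formula (\ref{e:mj}) holds everywhere by continuity. If $(\gamma,\Lambda)=\omega(y,\Lambda)$ for a parameter in normal form, then $(c\gamma,\Lambda+\kappa)=\omega(y,\Lambda+\kappa)$. The real parts of these two parameters differ by a bounded amount. Hence $D_k^nm_j$ is moderate, and so is $m_j$ by Lemma \ref{l:div}.
\end{proof}

\subsection{The multiplier theorem}
Let $m\in\Omod(\Omega)$ and $f\in\cS(G)$. We write $m\star f$ for a function in $\cS(G)$, if there is one, such that
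\begin{equation}\label{e:star}
\pi(m\star f)=m(\omega(\pi))\,\pi(f)
\end{equation}
for all principal series $\pi$. By continuity it suffices to check this on a dense set of parameters. By Lemma \ref{l:reps}(a), the identity then holds for all irreducible $\pi$. In particular, $m\star f$ is unique.

\begin{lemma}\label{l:sph}
If $h\in C_c^\infty(K\backslash G/K)$, then $m\star h$ exists.
\end{lemma}

\begin{proof}
We follow J.-Ph.~Anker \cite{An}. Let $\pi_\lambda$, $\lambda\in\fa_\C^*$, be the spherical principal series and $\tilde h$ the spherical transform. The function $m(\omega(\pi_\lambda))\tilde h(\lambda)$ is entire, invariant under the restricted Weyl group, and rapidly decreasing for bounded $\Re\lambda$. So it is the Laplace transform of a smooth function $a$ on $\fa$ whose derivatives decrease faster than every exponential.

By a radial partition of unity write $a=\sum_{j\ge0}a_j$, with $a_j$ supported where $j-1\le|H|\le j+1$. By the theorem of Helgason and Gangolli (see \cite[\S5.5]{BS}), in its version with supports \cite{Ga}, the Laplace transform of $a_j$ is the spherical transform of a function $h_j$ supported in the ball of radius $j+1$. The Plancherel density has polynomial growth. Hence every power of the Casimir element maps $h_j$ to a function of $L^2$-norm $O(e^{-rj})$, for all $r$. By ellipticity the same holds for all $L_uR_{u'}h_j$. Thus $\sum h_j$ converges in $\cS(G)$, and the sum is $m\star h$.
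\end{proof}

\begin{prop}\label{p:mult}
For $m\in\Omod(\Omega)$, the function $m\star f$ exists for every $f\in\cS(G)$, and $z_m:f\mapsto m\star f$ belongs to $\fZ(G)$.
\end{prop}

\begin{proof}
For $\varphi\in\cS(G)\otimes\End(F)$ put $\pi(\varphi)=\int\pi(g)\otimes\varphi(g)\,dg$. Write $Ff$ for the function $g\mapsto f(g)F(g)$, so that $\pi(Ff)=(\pi\otimes F)(f)$. The algebra $\cK$ acts on these functions by left derivatives and matrix multiplication, and $\pi(\beta\varphi)=\beta\,\pi(\varphi)$.

Let $h$ be as in Lemma \ref{l:sph}, and put
$$
\varphi=\sum_j\beta_j'\bigl(F\,(m_j'\star h)\bigr).
$$
Let $\pi$ and $\pi'$ be as in Lemma \ref{l:reps}(b), and let $v$ belong to the summand $\pi'$. By (\ref{e:c2}),
$$
\pi(\varphi)v=\sum_jm_j'(\omega(\pi'))\,\beta_j'\,\pi'(h)v=m(\omega(\pi))\,\pi(Fh)v.
$$
Taking matrix entries, we see that $m\star f$ exists for all $f$ in the span $\mathcal E$ of $\C[\mathbf G]\cdot C_c^\infty(K\backslash G/K)$. This span is dense in $\cS(G)$. Indeed, for $f\in C_c^\infty(G)$ take $h=1$ on the support of $f$, and approximate $f$ with all derivatives by polynomials on the support of $h$.

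Next let $f$ be any function for which $m\star f$ exists. In the same way, (\ref{e:c1}) gives
$$
\pi\bigl(F(m\star f)\bigr)=\sum_jm_j(\omega(\pi))\,\pi\bigl(\beta_j(Ff)\bigr)
$$
for a dense set of principal series, hence for all irreducible $\pi$. The map $\dt\to\fc$ is finite and the $m_j$ are moderate. So there are finitely many $q_l\in Z(\fg)$ with $|m_j(\omega(\pi))|\le\sum_l|q_l(\Lambda)|$ for all tempered $\pi$, where $\Lambda$ is the infinitesimal character of $\pi$. The Plancherel formula yields
$$
\|F(m\star f)\|_2\le C\sum_{j,l}\|L_{q_l}\beta_j(Ff)\|_2 .
$$
The right side is a continuous seminorm of $f$.

Since $L_uR_{u'}(m\star f)=m\star L_uR_{u'}f$, this estimate controls all the seminorms (\ref{e:semi}) of $m\star f$. Thus $f\mapsto m\star f$ extends continuously from $\mathcal E$ to $\cS(G)$, and (\ref{e:star}) persists. By uniqueness the extension commutes with translations.
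\end{proof}

\section{Endomorphisms of the Gelfand--Graev representation}\label{s:GG}
\subsection{Whittaker functionals}
In this section $G$ is quasi-split. Let $B=TN$ be a Borel subgroup, $\bar B$ its opposite, and $G=NAK$ a compatible Iwasawa decomposition. Put $\pi_\chi=\Ind_{\bar B}^G\chi$ for $\chi\in\Phi$. Fix a non-degenerate unitary character $\psi$ of $N$.

Let $\Wh(\pi)$ be the space of continuous functionals $\eta$ with $\eta\circ\pi(n)=\psi(n)\eta$ for $n\in N$. We call $\pi$ \emph{generic} if $\Wh(\pi)\ne0$. For a standard Levi subgroup $M$ we use the restriction of $\psi$ to $N\cap M$. We need the following facts; see \cite{CHM} and \cite[Ch.~15]{W} for the first two, and \cite{K3}, \cite{V1} for the third.
\begin{enumerate}
\item[(W1)] The functor $\Wh$ is exact.
\item[(W2)] The space $\Wh(\pi_\chi)$ is spanned by the Jacquet integral $\eta_\chi$, which is holomorphic in $\chi$ and never zero. If $P$ is a standard parabolic subgroup, then $\Ind_{\bar P}^G\sigma$ is generic if and only if $\sigma$ is.
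\item[(W3)] An irreducible representation is generic for some $\psi$ if and only if its Gelfand--Kirillov dimension has the maximal value $\dim N$. Every discrete series packet has a $\psi$-generic member.
\end{enumerate}

For $\varphi\in\cS(G)$ put $\varphi_\psi(g)=\int_N\psi(n)\varphi(ng)\,dn$. The \emph{Gelfand--Graev representation} $\cW$ is the space of these functions, with the quotient topology and the action by right translation. We write $\End_G(\cW)$ for its algebra of continuous intertwining operators. Each $\eta\in\Wh(\pi)$ gives a continuous invariant pairing
$$
\langle\varphi_\psi,v\rangle_\eta=\int_{N\backslash G}\varphi_\psi(g)\,\eta(\pi(g)v)\,dg=\eta(\pi(\varphi)v).
$$
By Frobenius reciprocity every such pairing comes from a unique $\eta$. The pairings with irreducible representations separate the points of $\cW$, by the abstract Plancherel decomposition of $L^2(N\backslash G,\psi^{-1})$, see \cite{B2}.

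\begin{lemma}\label{l:mE}
Let $E\in\End_G(\cW)$. There is an $m_E\in\cO(\Phi)$ such that
\begin{equation}\label{e:mE}
\langle Ef,v\rangle_\eta=m_E(\chi)\langle f,v\rangle_\eta
\end{equation}
for every subquotient $\pi$ of $\pi_\chi$ and all $\eta\in\Wh(\pi)$. The function $m=m_E$ determines $E$, and has the following property.
\begin{enumerate}
\item[$(*)$] For every submodule $V'$ of a jet module $V$, the module $(mV'+V')/V'$ is not generic.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula $\langle Ef,v\rangle_\eta=\langle f,v\rangle_{E\eta}$ defines an endomorphism of the functor $\Wh$. On $\Wh(\pi_\chi)$ it is a scalar $m_E(\chi)$, which is holomorphic by (W2). By (W1) it is the same scalar on all subquotients. Since the pairings separate points, $m_E$ determines $E$.

By (W1) and a dimension count, $\Wh(V)$ is spanned by Taylor coefficients of Jacquet integrals. Differentiating (\ref{e:mE}), we find $E\eta=\eta\circ m$ for $\eta\in\Wh(V)$. If $\eta$ vanishes on $V'$, then so does $E\eta$, by naturality. Thus every Whittaker functional of $V/V'$ vanishes on $(mV'+V')/V'$, and $(*)$ follows from (W1).
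\end{proof}

\subsection{The relations in rank one}
\begin{prop}\label{p:rel}
If $m\in\cO(\Phi)$ has property $(*)$, then $m\in\cO(\Omega)$.
\end{prop}

\begin{proof}
If $\pi_\chi$ and $\pi_{\chi'}$ have isomorphic generic subquotients, then $m(\chi)=m(\chi')$. To see this, apply $(*)$ to the preimage in $\pi_\chi\oplus\pi_{\chi'}$ of the graph of an isomorphism. In particular, $m$ is $W^\theta$-invariant. By Lemma \ref{l:crit} it remains to show that $m$ descends at $\chi_0\in\Phi_1$. We may assume that $Q(\chi_0)\ne\{0\}$.

After conjugation by $W^\theta$, the integral coroots of $\chi_0$ belong to a standard Levi subgroup $M$ of semisimple real rank one. By the description of stabilizers in $W\ltimes Q$, the set $Q(\chi_0)$ is the same for $M$ as for $G$, and $\dt/W_M\to\fc$ is a local isomorphism at $d\chi_0$. Moreover, by induction in stages and (W2), property $(*)$ holds for jet modules of $M$. So we may assume that $G=M$. The derived algebra is then $\mathfrak{sl}_2(\R)$, $\mathfrak{sl}_2(\C)$ or $\mathfrak{su}(2,1)$.

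\emph{The case of $\mathfrak{sl}_2(\R)$.} Here $Q(\chi_0)=\{0,-k\alpha\}$, where $k=\alpha^\vee(d\chi_0)$ is a non-zero integer. We claim that
\begin{equation}\label{e:cross}
m(\chi)=m(\chi\alpha^{-k})\qquad\hbox{whenever }\alpha^\vee(d\chi)=k.
\end{equation}
If $\chi(\alpha^\vee(-1))=(-1)^k$, then $\chi\alpha^{-k}=s_\alpha\chi$ and we are done. Otherwise $\chi\alpha^{-k}=s_\alpha(\chi\varepsilon)$, where $\varepsilon$ is the sign character $G\to{\rm PGL}_2(\R)\to\{\pm1\}$. In this case $\pi_\chi$ has a finite dimensional constituent, and the complementary subquotient $D$ restricts to ${\rm SL}_2(\R)$ as a sum $D^+\oplus D^-$ of two discrete series. Thus $D$ is generic. The operator equal to $\pm1$ on $D^\pm$ is an isomorphism $D\simeq D\otimes\varepsilon$. Hence $m(\chi)=m(\chi\varepsilon)$, which proves (\ref{e:cross}).

Regard $t=\alpha^\vee-k$ as a function on $\fc$ near the regular point $d\chi_0$. It takes opposite values at $d\chi$ and $d\chi-k\alpha$. By (\ref{e:cross}), the function
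$$
\tilde m(\chi,\Lambda)=\frac{m(\chi)+m(\chi\alpha^{-k})}2+\frac{m(\chi)-m(\chi\alpha^{-k})}{2\,t(d\chi)}\;t(\Lambda)
$$
is holomorphic. It satisfies (\ref{e:desc}).

\emph{The other two cases.} The real points of the adjoint group are now connected. Let $Z_K$ be the intersection of $K$ with the center of $G$. The pair $(K/Z_K,(T\cap K)/Z_K)$ is $({\rm SO}(3),{\rm SO}(2))$ or $({\rm U}(2),{\rm U}(1)\times1)$. The characters $\chi_0\kappa$, $\kappa\in Q(\chi_0)$, agree on $Z_K$.

The weights of $T\cap K$ in a $K$-type form an unbroken string. Consider the $K$-types whose string contains all the $\chi_0\kappa$. The sum of the dimensions of those of norm at most $r$ grows like $r^2$ in the first case and like $r^3$ in the second. In both cases the exponent is $\dim N$.

All non-degenerate characters of $N$ are conjugate under $T$. So by (W3) a non-generic irreducible representation has Gelfand--Kirillov dimension less than $\dim N$. The corresponding sum over its $K$-types is then $O(r^{\dim N-1})$, see \cite[Thm.~1.2]{V1}. Consequently there is a $K$-type $\tau$ which occurs in every $\pi_{\chi_0\kappa}$, but in none of their non-generic constituents.

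Let $V$ be the sum of the $n$-jets at the points $\chi_0\kappa$, and $P_\tau$ the projection onto its $\tau$-isotypic part. By $(*)$ and the choice of $\tau$, the operator $mP_\tau$ preserves all submodules of all powers of $V$. By Lemma \ref{l:BS} it comes from $\mathbb H(G,K)$. As $\tau$ is irreducible under $\mathfrak k$, it has the form $P_\tau uP_\tau$ with $u\in U(\fg)$. It commutes with $K$, so we may take $u\in U(\fg)^K$.

For the present Lie algebras $U(\fg)^K$ is generated by $Z(\fg)$ and $Z(\mathfrak k)$, see \cite{Kn}. Hence we may take $u\in Z(\fg)$. Since $\tau$ occurs in each summand, $m(\chi\kappa)$ and $u(d\chi+\kappa)$ have the same $n$-jet at $\chi_0$, for every $\kappa\in Q(\chi_0)$.

The sum of the local rings of $\Phi$ at the points $\chi_0\kappa$ is a finite module over the local ring of $\fc$ at $d\chi_0$. As $n$ is arbitrary, $m$ lies in the closure of the submodule generated by $1$. By Krull's intersection theorem it lies in that submodule. This gives (\ref{e:desc}), with $\tilde m$ independent of its first variable.
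\end{proof}

\subsection{The growth estimate}
\begin{prop}\label{p:growth}
For $E\in\End_G(\cW)$, the function $m_E\in\cO(\Omega)$ is moderate.
\end{prop}

\begin{proof}
Fix $R$, and let $\phi=(y,\Lambda)$ satisfy $|\Re\phi|\le R$. Put $h=2+|\Lambda|$. We write $x\prec x'$ if $x\le h^Cx'$ with $C$ independent of $\phi$. For $H\in\fa$ put $\ell(H)=|H_0|+\sum_\alpha|\alpha(H)|$, where $H_0$ is the central component and $\alpha$ runs over the simple restricted roots. Extend $\ell$ to $G$ by $\ell(n\exp(H)k)=\ell(H)$. We will find a Whittaker function with eigenvalue $m_E(\omega(\phi))$ whose weighted maximum is attained where $\ell=O(\log h)$.

\emph{Step 1.} The parameter $\phi$ comes from a discrete parameter of a standard Levi subgroup. Induce a generic member of its packet, and let $\pi$ be a generic constituent of the result. Then $\omega(\pi)=\omega(\phi)$. The $L^2$-norm over $K$ gives a Hilbert norm on $\pi$ with $\|\pi(a)\|\le e^{r_0\ell(a)}$ for $a\in A$, where $r_0$ depends only on $R$. Fix $0\ne\eta\in\Wh(\pi)$. We claim that for each smooth vector $v$,
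\begin{equation}\label{e:apriori}
\sup_{a\in A}|\eta(\pi(a)v)|\,e^{-r_0\ell(a)}<\infty .
\end{equation}

Choose $\varphi_0\in C_c^\infty(N)$ with $\eta\circ\pi(\varphi_0)=\eta$, and apply (\ref{e:par}) to the group $\bar B$. The products $\varphi_0*\varphi_i$ are in $C_c^k(G)$. For large $k$ this gives $|\eta(v)|\le C\sum_i\|\pi(u_i)v\|$, with finitely many $u_i\in U(\bar{\mathfrak b})$. Hence
$$
|\eta(\pi(a)v)|\le C_v\,e^{r_0\ell(a)}\max_\alpha(1,a^\alpha)^{l},
$$
with $l$ independent of $v$. For a root vector $X$ of a positive restricted root $\beta$ we have
\begin{equation}\label{e:X}
\eta(\pi(a)\pi(X)v)=a^\beta d\psi(X)\,\eta(\pi(a)v).
\end{equation}
For each simple $\alpha$ choose a root vector $X_\alpha$ with $d\psi(X_\alpha)\neq0$. Applying the last estimate to $\pi(X_\alpha)^lv$ as well as to $v$, we obtain (\ref{e:apriori}).

\emph{Step 2.} Let $H_\alpha\in\fa\cap[\fg,\fg]$ be the basis dual to the simple roots. Let $\fm_\alpha+\mathfrak n_\alpha$ be the maximal parabolic subalgebra defined by $H_\alpha$. The element $H_\alpha$ is integral over the image of the Harish-Chandra homomorphism $Z(\fg)\to Z(\fm_\alpha)$. So there is a monic polynomial $P_\alpha$ with coefficients in $Z(\fg)$ such that
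\begin{equation}\label{e:P}
P_\alpha(H_\alpha)\in\mathfrak n_\alpha U(\fg).
\end{equation}
Let $\mu_{\alpha i}$ be its roots when the coefficients are evaluated at $\Lambda$. Their number is independent of $\phi$, and $|\mu_{\alpha i}|\prec1$. We can therefore choose $r$ in a fixed interval $[r_0+1,r_1]$ such that $|r+\Re\mu_{\alpha i}|\ge1$ for all $\alpha$ and $i$.

A lowest $K$-type of $\pi$ has norm $O(h)$, see \cite{V2}. Let $V_\tau$ be an irreducible subspace of this type, and let $\Psi(g)\in V_\tau^*$ be the restriction of $\eta\circ\pi(g)$. The function $\Psi$ is non-zero, and its norm is left $N$-invariant and right $K$-invariant. By (\ref{e:apriori}), $|\Psi|e^{-r\ell}$ attains its maximum $S>0$ at a point $a_1=\exp H_1$. Since $r>r_0$, the central component of $H_1$ is zero.

The Laplacian of a basis adapted to the Cartan decomposition acts on $V_\tau$ by a scalar of size $O(h^2)$. Also, $\ell$ changes by a bounded amount under right translation by a compact set. So (\ref{e:par}) gives, for each fixed $u\in U(\fg)$,
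\begin{equation}\label{e:der}
|R_u\Psi(g)|\prec S\,e^{r\ell(g)}\qquad(g\in G).
\end{equation}

\emph{Step 3.} We show that $e^{\ell(H_1)}\prec1$. From (\ref{e:X}) and (\ref{e:der}) at $a_1$ we get $e^{\alpha(H_1)}\prec1$ for each simple $\alpha$. For the opposite bound, suppose that $L=-\alpha(H_1)\ge4$. Put
$$
q(t)=e^{-rt}\,\Psi(\exp(H_1-tH_\alpha))/|\Psi(a_1)|\qquad(t\ge-L).
$$
In this range $\ell(H_1-tH_\alpha)=\ell(H_1)+t$. Thus $|q(t)|\le|q(0)|=1$, and each fixed derivative of $q$ is $\prec1$ by (\ref{e:der}).

The only root of $\mathfrak n_\alpha$ on whose root space $d\psi$ is non-zero is $\alpha$. So (\ref{e:P}), (\ref{e:X}) and (\ref{e:der}) imply
$$
|\mathcal Pq(t)|\prec e^{-L-t},\qquad\hbox{where }\ \mathcal P=\prod_i\Bigl(\frac d{dt}+r+\mu_{\alpha i}\Bigr).
$$
By the choice of $r$, each factor of $\mathcal P$ has a fundamental solution bounded by $e^{-|t|}$. Their convolution $J$ is a fundamental solution of $\mathcal P$ with $|J(t)|\le Ce^{-|t|/2}$.

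Let $\zeta$ be a translate of a fixed cutoff function, equal to $0$ for $t\le-L/2$ and to $1$ for $t\ge1-L/2$. The function $\zeta q$ is bounded with all derivatives, so $\zeta q=J*\mathcal P(\zeta q)$. We have $|\zeta\mathcal Pq|\prec e^{-L/2}$. The remaining part of $\mathcal P(\zeta q)$ is $\prec1$ and supported in $[-L/2,1-L/2]$. Hence $1=|q(0)|\prec e^{-L/4}$, as required.

\emph{Step 4.} Let $\varphi\ge0$ be a rescaled bump function of integral one, supported in $a_1\exp\{|X|\le h^{-C}\}$. If $C$ is a sufficiently large constant, (\ref{e:der}) gives $|\int_G\varphi\Psi|\ge\frac12|\Psi(a_1)|\ge\frac12S$. By Step 3, each fixed continuous seminorm of $\varphi\in\cS(G)$ is $\prec1$. Using (\ref{e:mE}) and the continuity of $E$, we conclude that
$$
\tfrac12S\,|m_E(\omega(\phi))|\le\Bigl|\int_{N\backslash G}(E\varphi_\psi)\,\Psi\Bigr|\le S\int_{N\backslash G}|E\varphi_\psi|\,e^{r_1\ell}\prec S .
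$$
This is the required estimate.
\end{proof}

\section{The Bernstein center}\label{s:main}
\subsection{Proof of the main theorem}
\begin{thm}\label{t:main}
Let $G$ be the group of real points of a connected reductive group.
\begin{enumerate}
\item[(a)] There is a unique algebra homomorphism $m\mapsto z_m$ from $\Omod(\Omega)$ to $\fZ(G)$ such that $\hat z_m(\pi)=m(\omega(\pi))$ for all irreducible $\pi$.
\item[(b)] If $G$ is quasi-split, this homomorphism is an isomorphism. Moreover, the formula $E_z\varphi_\psi=(z\varphi)_\psi$ defines an isomorphism $z\mapsto E_z$ from $\fZ(G)$ onto $\End_G(\cW)$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) follows from Proposition \ref{p:mult}, since $\hat z$ determines $z$.

Let $G$ be quasi-split and $z\in\fZ(G)$. For irreducible $\pi$ and $\eta\in\Wh(\pi)$ we have
\begin{equation}\label{e:Ez}
\langle(z\varphi)_\psi,v\rangle_\eta=\hat z(\pi)\langle\varphi_\psi,v\rangle_\eta .
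\end{equation}
These pairings separate points. So $E_z$ is well defined, and it is continuous for the quotient topology.

By Lemma \ref{l:mE} and Propositions \ref{p:rel} and \ref{p:growth}, the map $E\mapsto m_E$ is an injection of $\End_G(\cW)$ into $\Omod(\Omega)$. By (\ref{e:Ez}), the composite
$$
\Omod(\Omega)\longrightarrow\fZ(G)\longrightarrow\End_G(\cW)\longrightarrow\Omod(\Omega)
$$
is the identity. If $E_z=0$, then $\hat z$ vanishes on the irreducible principal series, which are generic and dense. Then $\pi_\chi(zf)=0$ for all $\chi$ and $f$, so $z=0$. Thus the second and third maps are injective, and all three are bijective.
\end{proof}

By Lemma \ref{l:many}, two irreducible representations of a quasi-split group give the same character of $\fZ(G)$ exactly when they give the same point of $\Omega$.

\subsection{Scalar Arthur--Campoli relations}
\begin{cor}
Let $G$ be quasi-split and $m\in\cO(\Phi)$. Multiplication by $m$ preserves the space of holomorphic solutions of the Arthur--Campoli relations if and only if $m\in\cO(\Omega)$. If $G$ is split, this means that $m$ is $W$-invariant and satisfies {\rm(\ref{e:cross})} for all roots $\alpha$ and all $k\in\Z$.
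\end{cor}

\begin{proof}
By \cite[Prop.~3.3 and \S5]{BS}, a $K\times K$-finite holomorphic family satisfies the relations exactly when it preserves all submodules of all jet modules. The projections onto finitely many $K$-types do so. Hence the condition on $m$ says that $m$ preserves all these submodules. This implies $(*)$, so $m\in\cO(\Omega)$ by Proposition \ref{p:rel}.

Conversely, let $m\in\cO(\Omega)$ and let $\pi$ be a jet module. By Lemma \ref{l:many} we may assume that $m$ is moderate. Differentiating (\ref{e:star}) gives $m\,\pi(f)=\pi(z_mf)$, so $m$ preserves all submodules.

For split $G$ the stated conditions are necessary, because they compare characters with the same image in $\Omega$. They are sufficient by Lemma \ref{l:crit} and the first case in the proof of Proposition \ref{p:rel}.
\end{proof}

\subsection{Stability and functoriality}
\begin{cor}
Let $G$ be quasi-split and $z\in\fZ(G)$.
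\begin{enumerate}
\item[(a)] The function $\hat z$ is constant on $L$-packets. If the stable orbital integrals of $f\in\cS(G)$ vanish, then so do those of $zf$. The distribution $f\mapsto(zf)(e)$ is stable.
\item[(b)] Let $G'$ be the group of real points of any connected reductive group, and $\xi:{}^LG'\to{}^LG$ an $L$-homomorphism between the Weil forms of the $L$-groups. There is a unique $\xi^*z\in\fZ(G')$ which acts on the packet of each parameter $\phi$ by the scalar by which $z$ acts on the packet of $\xi\circ\phi$.
\item[(c)] Suppose that $\xi$ is a bounded endoscopic embedding. If $f\in\cS(G)$ and $f'\in\cS(G')$ have matching orbital integrals, then so do $zf$ and $(\xi^*z)f'$.
\end{enumerate}
\end{cor}

\begin{proof}
Write $z=z_m$. Then $\hat z=m\circ\omega$ is constant on packets. By \cite{Sh1}, the stable orbital integrals of $f$ vanish if and only if all stable tempered characters vanish on $f$. In that case $f(e)=0$ by the Plancherel formula. This proves (a).

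For (b), write $\xi(w)=w^\mu\bar w^{\mu'}\rtimes w$ for $w\in\C^\times$. Here $\mu$ centralizes the image of $\dG'$. Let $\tilde\xi$ be the induced map of universal covers. Composition of parameters with $\xi$ is described by
$$
(g\theta',x)\mapsto\bigl(\exp(\pi i\mu)\,\xi(g\rtimes j),\ \tilde\xi(x)e(\mu)\bigr),\qquad\Lambda\mapsto d\xi(\Lambda)+\mu,
$$
where we project to the Galois form of ${}^LG$. These formulas are compatible with conjugation. They define maps $\cY'\to\cY$ and $\fc'\to\fc$, the first of which is holomorphic by Lemma \ref{l:Y}. We obtain a holomorphic map $\Omega'\to\Omega$. It increases $1+|\Re\phi|$ and $1+|\Lambda|$ by at most bounded factors, so the pull-back of $m$ is moderate. Now apply Theorem \ref{t:main}(a) to $G'$.

By \cite{Sh2}, matching of orbital integrals is equivalent to the endoscopic character identities for all tempered parameters $\phi$ of $G'$. The two multipliers multiply both sides of such an identity by $m(\omega(\xi\circ\phi))$. This proves (c).
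\end{proof}

\end{document}
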